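\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\fbi}{f^{\mathrm{bi}}}
\newcommand{\fref}{f^{\mathrm{ref}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Cov}{Cov}

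\title{Finite-size corrections for random Euclidean matching problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how fast the rescaled average cost of the bipartite matching between two samples of $n$ uniform points converges to its limit, in every dimension $d\ge3$ and for every power $p>1$ of the distance. On the cube the correction is positive and of exact order $n^{-1/d}$, with an extra factor $\log n$ if $d=3$. On the torus it is $O(n^{(2-d)/d})$, and for $p=2$ we prove the expansion predicted by Caracciolo, Lucibello, Parisi and Sicuro, including its coefficient. The same results hold for the matching to the uniform measure. The proofs combine a method of images with Green function estimates for semi-discrete optimal transport.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the second term in the asymptotic expansion of the cost of random Euclidean matching in dimension $d\ge3$. Let $\Omega$ be the cube $Q=[0,1]^d$ or the flat torus $\T=\R^d/\Z^d$, let $(X_i)$, $(Y_i)$ be independent uniform points in $\Omega$, and set
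\begin{align*}
\fbi_\Omega(n)&=n^{\frac pd}\,\EE\Big[\frac1n\min_\pi\sum_{i=1}^n\dist(X_i,Y_{\pi(i)})^p\Big],\\
\fref_\Omega(n)&=n^{\frac pd}\,\EE\Big[W_p^p\Big(\frac1n\sum_{i=1}^n\delta_{X_i},1\Big)\Big],
\end{align*}
where $\pi$ ranges over permutations and $W_p$ is the Wasserstein distance.

Extending \cite{DY,BM,BB,DSS}, Goldman and Trevisan \cite{GT} proved that for $d\ge3$ and $p\ge1$, $\fbi_Q(n)$ and $\fref_Q(n)$ converge to positive constants $\fbi_\infty$ and $\fref_\infty$. Their sub-additivity argument gives the one-sided bounds
\[
\fbi_Q(n)\ge\fbi_\infty-Cn^{\frac{2-d}{2dp}},\qquad \fref_Q(n)\ge\fref_\infty-Cn^{\frac{2-d}{2d}}.
\]
Our main result gives the sign and the exact order of the error.\footnote{We write $A\les B$ if $A\le CB$ with $C$ depending only on $d$, $p$ and on the parameters shown as subscripts, and $A\sim B$ if $A\les B\les A$. In a hypothesis, $A\gg1$ means that $A$ exceeds a sufficiently large such constant.}

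\begin{theorem}\label{thm:cube}
Let $d\ge3$, $p>1$, and let $f$ stand for $\fbi$ or $\fref$. For $n\gg1$,
\begin{equation}\label{eq:cube}
f_Q(n)-f_\infty\sim\begin{cases}n^{-\frac13}\log n&\text{if }d=3,\\ n^{-\frac1d}&\text{if }d\ge4.\end{cases}
\end{equation}
If $d=3$ and $p=2$, then
\[
\fbi_Q(n)=\fbi_\infty+\frac{1}{2\pi}n^{-\frac13}\log n+O\big(n^{-\frac13}\sqrt{\log n}\big),
\]
and the same holds for $\fref$ with $\frac1{4\pi}$ in place of $\frac1{2\pi}$.
\end{theorem}

Caracciolo, Lucibello, Parisi and Sicuro \cite{CLPS} predicted a correction of order $n^{(2-d)/d}$, with an explicit coefficient for $p=2$. This prediction is quoted for the cube in \cite{GT}, where by \eqref{eq:cube} a boundary term dominates it. On the torus it is correct. Let $Z_d$ be the analytic continuation of the Epstein zeta function $s\mapsto\sum_{k\in\Z^d\setminus\{0\}}|k|^{-2s}$.

\begin{theorem}\label{thm:torus}
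Let $d\ge3$, $p>1$, and let $f$ stand for $\fbi$ or $\fref$. Then
\begin{equation}\label{eq:torus}
|f_\T(n)-f_\infty|\les n^{\frac{2-d}{d}}.
\end{equation}
If $p=2$, there is $\alpha=\alpha(d)>0$ such that
\[
\fbi_\T(n)=\fbi_\infty+\frac{Z_d(1)}{2\pi^2}\,n^{\frac{2-d}d}+O\big(n^{\frac{2-d}d-\alpha}\big),
\]
and the same holds for $\fref$ with $4\pi^2$ in place of $2\pi^2$.
\end{theorem}

To our knowledge, no upper bound on $f_Q(n)-f_\infty$ with a rate was available. The equality of the limits for different boundary conditions is proved in \cite{HGT,HW}, and the fluctuations of the quadratic cost around its mean are identified in \cite{FM,Feng}. In dimension two the leading term is found in \cite{AST,AGGT}, and Xu \cite{Xu} obtained the next one for $p=2$.

The proof also controls the edges of the optimal matching.

\begin{corollary}\label{cor:strong}
Let $d\ge3$, $p>1$, $\Omega\in\{Q,\T\}$, and let $\pi$ be optimal for the power $p$. For every $q\ge1$,
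\[
\EE\Big[\frac1n\sum_i\dist(X_i,Y_{\pi(i)})^q\Big]\les_q n^{-\frac qd}.
\]
Moreover $n^{\frac pd-1}\sum_i\dist(X_i,Y_{\pi(i)})^p\to\fbi_\infty$ almost surely.
\end{corollary}

A transfer from $p$ to $q$ of this kind was conjectured in \cite{DMT}. Goldman, Koch and Trevisan \cite{GKT} proved it on the torus up to logarithmic factors.

Let us comment on the proofs. By an identity of Xu \cite{Xu}, the bipartite problem has the same average cost as a matching to the reference measure with exponential weights, so the two problems can be treated together. We rescale to unit density. The cube and the torus of side $L/2$ are both quotients of the torus of side $L$ by a group of order $2^d$. We therefore compare a symmetric and an independent sample on the same torus, replacing one orbit at a time by independent points, as in Lindeberg's method. The first order terms cancel. What remains is the interaction of a point with its images, which we show to decay like a Green function. On the torus the images are at distance of order $L$, which gives $L^{2-d}$. On the cube a point at distance $z$ from the boundary has an image at distance $2z$, which gives $L^{-1}\int_1^Lz^{2-d}dz$. A related interpolation between ensembles is used in stochastic homogenization in \cite{CJOX}.

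The Green function bound is proved by De Giorgi's method for a degenerate network, in the spirit of \cite{Tru,ADS}. It requires high moments of the transport distances, also near the boundary. Iterating Koch's linearization theorem \cite{Koch}, which is close to the large-scale regularity theory of \cite{GKT}, gives these moments up to a factor $L^\eps$. We remove this loss by feeding the convergence rate back into the moment bound.

Some questions remain open. We use $p>1$ in Lemmas \ref{lem:mid} and \ref{lem:morrey} and obtain nothing for $p=1$. We do not identify the coefficient in \eqref{eq:cube} unless $(d,p)=(3,2)$, and for $p\neq2$ we do not prove a lower bound matching \eqref{eq:torus}.

Section \ref{sec:not} fixes the notation. Section \ref{sec:main} contains the estimates on long edges and on the response to an added atom. Section \ref{sec:images} compares symmetric and independent samples, and Section \ref{sec:moments} proves the moment bounds. The results above are deduced in Section \ref{sec:proofs}.

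\section{Notation and preliminary results}\label{sec:not}

From now on $d\ge3$, $p>1$ and $m=2^d$. The constants $c,C>0$ may change from line to line, also when they appear as exponents. Sums over scales $s$, $z$, $R$ run over powers of two. Functions and measures on $\T_L=\R^d/L\Z^d$ are identified with their periodic lifts, balls are balls of $\R^d$, and $|x|_L=\dist(x,L\Z^d)$. We assume $L\gg1$, since all our estimates are trivial for bounded $L$.

\subsection{Optimal transport}
We refer to \cite{San} for the facts recalled here. For a finite atomic measure $\mu$ on a cube or torus $\Omega$, let
\[
F_\Omega(\mu)=W_p^p(\mu,\kappa),\qquad\kappa=\mu(\Omega)/|\Omega|,
\]
and write $F=F_{\T_L}$. On $\T_L$ there is a unique pair of periodic functions with $\int_{\T_L}\psi=0$, $F(\mu)=\int_{\T_L}\phi\,d\mu$ and
\[
\psi(y)=\min_{x\text{ atom of }\mu}\big(|x-y|^p-\phi(x)\big),\qquad\phi(x)=\min_{y\in\R^d}\big(|x-y|^p-\psi(y)\big).
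\]
We let $g(x,y)=|x-y|^p-\phi(x)-\psi(y)\ge0$, and call $(x,y)\in\R^d\times\R^d$ an \emph{edge} if $g(x,y)=0$. By periodicity, the coordinates of $x-y$ are then at most $L/2$ in absolute value. Almost every $y$ belongs to exactly one edge $(Ty,y)$, where $Ty$ is an atom, and $T$ is the optimal map from $\kappa\,dy$ to $\mu$. The functional $F$ is convex with subgradient $\phi=\phi_\mu$, so that
\begin{equation}\label{eq:deriv}
F(\mu+\omega\delta_x)-F(\mu)=\int_0^\omega\phi_{\mu+t\delta_x}(x)\,dt.
\end{equation}

We use the following rescaled form of \cite[Theorem 1.1]{Koch}.

\begin{theorem}[Koch]\label{thm:koch}
Let $\pi$ be an optimal plan for the cost $|x-y|^p$ between finite measures $\lambda_1,\lambda_2$ on $\R^d$. Let $\#_r=(B_r\times\R^d)\cup(\R^d\times B_r)$, $\kappa_i=\lambda_i(B_r)/|B_r|$, and
\begin{align*}
E(r)&=r^{-d}\int_{\#_r}|x-y|^pd\pi,\\
D(r)&=\sum_{i=1,2}\Big(r^{-d}W_p^p(\lambda_i|_{B_r},\kappa_i\one_{B_r})+r^p\kappa_i^{1-p}|\kappa_i-1|^p\Big).
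\end{align*}
For every $\tau>0$ there are $\eps_\tau,C_\tau>0$ with the following property. If $E(4r)+D(4r)\le\eps_\tau r^p$, there is a vector field $V$ with $\sup_{B_r}|V|^p\les E(4r)+D(4r)$ and
\[
r^{-d}\int_{\#_r}|x-y-V(x)|^pd\pi\le\tau E(4r)+C_\tau D(4r).
\]
\end{theorem}

\subsection{Random samples}
Let $\omega,\omega_1,\omega_2,\dots$ be i.i.d.\ weights, either equal to $1$ or exponential with mean $1$. For $\Omega\in\{Q,\T\}$ set
\[
f_\Omega(n)=n^{\frac pd-1}\,\EE F_\Omega\Big(\sum_{i\le n}\omega_i\delta_{X_i}\Big).
\]
For unit weights $f_\Omega=\fref_\Omega$. For exponential weights, the normalized vector $(\omega_i/\sum_j\omega_j)_i$ is uniform on the simplex and independent of $\sum_j\omega_j$. Hence $f_\Omega=\fbi_\Omega$, by the following result \cite[Theorem 2]{Xu}.

\begin{theorem}[Xu]\label{thm:xu}
Let $Y_1,\dots,Y_n$ be i.i.d.\ with law $\lambda$ and let $c_1,\dots,c_n\in L^1(\lambda)$. Let $\mathsf T(w)$ be the minimum of $\sum_i\int c_i\,d\lambda_i$ over the decompositions $\lambda=\sum_i\lambda_i$ into nonnegative measures of masses $w_i$. If $W$ is uniform on the simplex, then
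\[
\EE\min_\pi\sum_ic_i(Y_{\pi(i)})=n\,\EE\,\mathsf T(W).
\]
\end{theorem}

In both cases $f_Q(n)\to f_\infty$ by \cite{GT}.

Let $\Gamma$ be one of two groups of isometries of $\T_L$, both of order $m$: the translations by $\frac L2\{0,1\}^d$, or the reflections $x\mapsto(\pm x_1,\dots,\pm x_d)$. Let $\Sigma$ be the union of the hyperplanes $\{x_k\in\frac L2\Z\}$. Each of the $m$ cubes of $\T_L\setminus\Sigma$ is a fundamental domain for $\Gamma$. For $z\ge1$ the slab
\[
\Sigma_z=\{x\in\T_L:\dist(x,\Sigma)\le z\}
\]
is $\Gamma$-invariant and has volume $|\Sigma_z|\sim\min(z,L)L^{d-1}$.

A \emph{block} is a single atom $\omega\delta_X$ or an orbit $\omega\sum_{\gamma\in\Gamma}\delta_{\gamma X}$, with $X$ uniform on $\T_L$. A \emph{sample} is a sum of independent blocks, all orbits being taken for the same group. We assume that $L^d$ is an integer. A sample is \emph{full} if it has $L^d$ atoms, and \emph{reduced} if it has between $L^d-m$ and $L^d$ atoms. Passing to the quotient $\T_L/\Gamma$, we see that for a full sample
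\begin{equation}\label{eq:quot}
\frac{\EE F(\mu)}{L^d}=\begin{cases}f_\T(L^d)&\text{if all blocks are single atoms,}\\ f_\T(L^d/m)&\text{if all blocks are translation orbits,}\\ f_Q(L^d/m)&\text{if all blocks are reflection orbits.}\end{cases}
\end{equation}
By Bernstein's inequality, for a full sample, a set $A$ of diameter $\les L$ and $\delta\le1$,
\begin{equation}\label{eq:bern}
\PP\big[|\mu(A)-|A||\ge\delta|A|\big]\le2\exp(-c\delta^2|A|).
\end{equation}

\begin{lemma}\label{lem:disc}
Let $\mu$ be a full sample and $1\le t\le r\le L$. Let $A$ be a cube of side $r$ or a ball of radius $r$, and $\kappa_A=\mu(A)/|A|$. With probability at least $1-Cr^de^{-ct}$,
\[
W_\infty(\mu|_A,\kappa_A\one_A)\les t\qquad\text{and}\qquad|\kappa_A-1|\le\frac{t}{10r}.
\]
\end{lemma}
\begin{proof}
Let $A$ be a cube. By \eqref{eq:bern}, with the stated probability every dyadic subcube $P$ of side $s\ge t$ satisfies $|\kappa_P-1|\le\frac1{10}(t/s)^{5/4}$. The Knothe rearrangement from $\kappa_P\one_P$ to the corresponding piecewise constant density on the children of $P$ then moves points by at most $Cs(t/s)^{5/4}$. These distances add up to at most $Ct$, and the last cubes have side $\sim t$. For a ball, use the images of the dyadic subcubes under a bi-Lipschitz volume preserving map from a cube onto the ball \cite{GHKR}.
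\end{proof}

\begin{definition}\label{def:scale}
Fix a constant $\rho_0\gg1$. A periodic $\frac1{10}$-Lipschitz function $\rho\ge\rho_0$ is a \emph{local scale} for $\mu$ if the following hold.
\begin{enumerate}
\item[(a)] Every edge satisfies $|x-y|\le\rho(y)^{1/4}$.
\item[(b)] For every $x$ and $r\ge\rho(x)$, the ball $B_r(x)$ contains at most $r^{d+1}$ atoms. If $r\le L$, at most $r^{1/4}$ of them have mass less than $r^{-d}$.
\end{enumerate}
We let $\rho_\mu$ be the infimum of the functions with these properties when the exponents $\frac14$ and $d+1$ are replaced by $\frac18$ and $d+\frac12$.
\end{definition}

A local scale is comparable to $\rho(x)$ on $B_{5\rho(x)}(x)$, so in local estimates we omit its argument. By (a), $|\nabla\phi|+|\nabla\psi|\les\rho^{(p-1)/4}$. For a reduced sample, $\rho_\mu\les L^8$.

\section{The main lemmas}\label{sec:main}

\subsection{Long edges}
The first lemma is a form of the usual $L^\infty$ bound in optimal transport, see \cite{BJR,Koch}. For a measurable map $S$, let
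\[
h_S(y)=g(Sy,y)+|Sy-y|^p.
\]

\begin{lemma}\label{lem:mid}
If $w$ is an endpoint of an edge of length at least $2s$, there is a ball $B\subset B_{2s}(w)$ of radius $cs$ such that $g\ges s^p$ on $B\times B$. In particular, for every $S$ we have $h_S\ges s^p$ on the concentric ball of half the radius.
\end{lemma}
\begin{proof}
Let $(x,y)$ be the edge and $D$ its length. Let $x',y'$ be within $\delta s$ of the point of $[x,y]$ at distance $s$ from $w$. Then
\begin{align*}
\phi(x')+\psi(y')&\le|x'-y|^p+|x-y'|^p-D^p\\
&\le(s+\delta s)^p+(D-s+\delta s)^p-D^p.
\end{align*}
The last expression decreases with $D$, so it is at most $(2(1+\delta)^p-2^p)s^p$. Since $p>1$, the coefficient is negative for small $\delta$.
\end{proof}

Let now $\mu,\mu'$ be two atomic measures with $\kappa,\kappa'\in[\frac12,2]$, and use primes for the objects attached to $\mu'$. Set
\[
u=\phi'-\phi,\qquad U=\psi-\psi'.
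\]
If $(x,y)$ is an edge of $\mu$, then $U(y)-u(x)=g'(x,y)\ge0$. If it is an edge of $\mu'$, then $u(x)-U(y)=g(x,y)\ge0$. In particular,
\begin{equation}\label{eq:sandwich}
u(Ty)\le U(y)\le u(T'y),\qquad u(T'y)-u(Ty)\ge g'(Ty,y).
\end{equation}
For a bounded interval $I$, let
\[
\Theta_I(t)=|I\cap(-\infty,t)|,\qquad e_I(y)=\Theta_I(u(T'y))-\Theta_I(u(Ty))\ge0.
\]
If $\bar\omega$ denotes the total variation of $\mu'-\mu$ on $\T_L$, then
\begin{equation}\label{eq:level}
\int_{\T_L}e_I=\int_{\T_L}\Theta_I(u)\,d\Big(\frac{\mu'}{\kappa'}-\frac\mu\kappa\Big)\les\bar\omega|I|.
\end{equation}

\begin{lemma}\label{lem:stab}
There is $\delta>0$ with the following property. If $\sigma\ge1$ is $\delta$-Lipschitz and the edges of $\mu$ satisfy $|x-y|\le\sigma(y)$, then the edges of $\mu'$ satisfy $|x-y|\les\sigma(y)+\bar\omega$.

In particular, if $\mu'-\mu\ge0$ has at most $m$ atoms, then $\rho_\mu+C(1+\bar\omega)^4$ is a local scale for $\mu'$.
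\end{lemma}
\begin{proof}
Fix $y_1$. Among the edges of $\mu'$, let $(x_0,y_0)$ maximize $|x-y|-|y-y_1|/10$, and let $D=|x_0-y_0|$. Then $|y_0-y_1|\le10D$, the edges $(x,y_1)$ of $\mu'$ have length at most $D$, and every edge of $\mu'$ satisfies $|x-y|\le D+|y-y_0|/10$.

We may assume that $\sigma(y_1)\le\delta D$, so that $\sigma\les\delta D$ on $B_{5D}(y_0)$. Hence $I=u(B_{3D}(y_0))$ has length $\les D^p$. Apply Lemma \ref{lem:mid} to $\mu'$ with $w=y_0$ and $s=D/2$. If $\delta$ is small, $T$ maps the half ball into $B$, so that $e_I\ges D^p$ there by \eqref{eq:sandwich}. Now \eqref{eq:level} gives $D^{d+p}\les\bar\omega D^p$, which proves the first claim. The second follows by taking $\sigma=\rho_\mu^{1/8}$.
\end{proof}

\begin{lemma}\label{lem:morrey}
Let $0<\eps<\frac1{100}$, let $\mu$ be a full sample, $x_0\in\R^d$ and $1\ll_\eps R\le\sqrt dL$. Outside an event of probability $\exp(-R^{c_\eps})$, the following holds. If
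\[
\int_{B_{8R}(x_0)}h_S\les R^{d+\eps p}
\]
for some map $S$, then all edges with an endpoint in $B_R(x_0)$ have length at most $R^{4\eps}$.
\end{lemma}
\begin{proof}
Take $x_0=0$. By Lemma \ref{lem:mid}, the edges with an endpoint in $B_{4R}$ are shorter than $R$. By the same lemma and a covering argument, for $s\le R$,
\[
|\{y\in B_{4R}:|Ty-y|\ge2s\}|\les|\{h_S\ge cs^p\}\cap B_{8R}|.
\]
Multiplying by $s^p$ and summing over $s$ gives $\int_{B_{4R}}|Ty-y|^p\les R^{d+\eps p}$.

The restriction of the periodic plan to a bounded set is optimal, since it is concentrated on edges. We apply Theorem \ref{thm:koch} to such a restriction, with balls centered at $x\in\Z^d\cap B_{2R}$ and radii $r_k=\theta^kR/(10\sqrt d)$, where $\theta\le\frac18$ is chosen below. Use Lemma \ref{lem:disc} with $t=R^\eps$, and \eqref{eq:bern} for $|\kappa-1|\le t/L$. Outside the exceptional event we get $D(r_k)\les R^{\eps p}$ and $\mu(B_{r_k}(x))\les r_k^d$, for all these $x$ and all $r_k\ge R^{2\eps}$. We have seen that $E(r_0)\les R^{\eps p}$.

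Suppose that $r_k\ge R^{3\eps}$ and that $E(r_k)/r_k^p$ is small. By Lemma \ref{lem:mid} with $S=T$, the edges with an endpoint in $B_{r_k/8}(x)$ are shorter than $r_k/8$. Theorem \ref{thm:koch} with $r=r_k/4$ and $\tau=\theta^d$ then gives
\[
E(r_{k+1})\le C_0E(r_k)+C_\theta R^{\eps p},
\]
with $C_0$ independent of $\theta$. Choose $\theta$ such that $2C_0\le\theta^{-\eps p}$. By induction,
\[
E(r_k)\les_\eps\theta^{-k\eps p}R^{\eps p}\le R^{2\eps p}
\]
as long as $r_k\ge R^{3\eps}$, and the smallness assumption persists. At the last such radius, the edges with an endpoint in $B_{r_k/8}(x)$ are shorter than $r_k\les_\eps R^{3\eps}$.
\end{proof}

\subsection{The response to one atom}
For two distinct atoms, let $c_{ij}(y)=|y-x_i|^p-|y-x_j|^p$.

\begin{lemma}\label{lem:pair}
Let $\rho=\rho(x_i)$ be a local scale and $|x_i-x_j|\le\rho$. For an interval $J$, the set $A=B_\rho(x_i)\cap\{c_{ij}\in J\}$ satisfies
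\[
\int_A|\nabla c_{ij}|\les\rho^{d-1}|J|,\qquad|A|\les\rho^C(1+|x_i-x_j|^{-C})|J|.
\]
Moreover, there is a periodic assignment $x_i\mapsto\hat x_i$ with $|\hat x_i-x_i|\le1$ such that $|x_i-x_j|\ges\rho^{-d-1}$ whenever $\hat x_i\ne\hat x_j$. In that case $|A|\les\rho^C|J|$.
\end{lemma}
\begin{proof}
Let $e$ be the direction of $x_j-x_i$. Then
\[
|\nabla c_{ij}|\sim\partial_ec_{ij}\sim|x_i-x_j|\,(|y-x_i|+|y-x_j|)^{p-2},
\]
and both bounds follow by integrating along lines parallel to $e$.

Let $N_i\le\rho(x_i)^{d+1}$ be the number of atoms in $\bar B_2(x_i)$. Link $x_i$ and $x_j$ if $|x_i-x_j|\le1/\max(N_i,N_j)$. If $\bar B_1(x_i)$ contains $N$ atoms, every link starting in this ball has length at most $1/N$. Hence a chain of distinct linked atoms starting at $x_i$ stays in the ball. We let $\hat x_i$ be a representative of the connected component of $x_i$.
\end{proof}

In the rest of this section, $\mu'=\mu+\omega\delta_b$, where $b$ is not an atom of $\mu$ and $\kappa,\kappa'\in[\frac12,2]$. We assume that $\rho\ge\omega$ is a local scale for both measures.

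\begin{proposition}\label{prop:green}
There is $q_0=q_0(d,p)$ such that, with $K_s(b)=\fint_{B_s(b)}\rho^{q_0}$, for every $y$,
\begin{equation}\label{eq:green}
|U(y)|+|u(y)|\les\sum_{1\le s\le4dL}K_s(b)\frac{s^2}{(s+|y-b|_L)^d}.
\end{equation}
\end{proposition}
\begin{proof}
Write $u_i=u(x_i)$, $V_i=T^{-1}(x_i)$, $V_i'=T'^{-1}(x_i)$, and $A_{ij}=V_i\cap V_j'$ for $i\ne j$. Unless $x_i$ is a copy of $b$,
\begin{equation}\label{eq:cells}
|V_i'|=(1-\vartheta)|V_i|,\qquad\vartheta=\frac{\omega}{\mu'(\T_L)}\le2\omega L^{-d}.
\end{equation}
In Steps 2 and 3 we use \eqref{eq:cells} only through $\big||V_i'|-|V_i|\big|\le2\vartheta\min(|V_i|,|V_i'|)$. Exchanging $\mu$ and $\mu'$, the arguments given there for $U$ thus apply to $-U$ as well.

For a ball $B$, the symbol $\cK$ stands for $\fint_B\rho^C$ with a varying exponent $C$. By Jensen's inequality it absorbs its own powers.

\medskip
\textit{Step 1.} [A gradient bound] On $\{T=T'\}$ we have $\nabla U=0$ a.e. On $A_{ij}$, the function $U-c_{ij}$ is constant, $u_i\le U\le u_j$, and $e_I=|I\cap[u_i,u_j]|$. By Lemma \ref{lem:pair}, for $A\subset A_{ij}$,
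\[
\int_A|\nabla\Theta_I(U)|\les\rho^C\min\big(|A|,|I\cap[u_i,u_j]|\big)\le\rho^C\Big(\int_Ae_I\Big)^{\frac12}.
\]
Each $j$ belongs to at most $\rho^{d+1}$ pairs with $A_{ij}\neq\emptyset$. Hence, for a ball $B$ of radius $1\le r\les L$,
\begin{equation}\label{eq:bv}
\int_B|\nabla\Theta_I(U)|\les\Big(\int_Be_I\Big)^{\frac12}\Big(\sum_{x_j\in T'(B),\ u_j>\inf I}\rho(x_j)^C\Big)^{\frac12}\les\big(|I|r^d\cK\big)^{\frac12}.
\end{equation}
In the last step we used \eqref{eq:level}, $\omega\le\rho$ and property (b).

\medskip
\textit{Step 2.} [Small scales] We claim that if $\rho=\rho(x_j)\le L$ and $B_\rho(x_j)$ contains no copy of $b$, then
\begin{equation}\label{eq:heavy}
|\{U\ge u_j-\vartheta\rho^C\}\cap B_\rho(x_j)|\ges\rho^{-d}.
\end{equation}
Let $\mathcal S$ be a nonempty set of atoms in $B_{\rho/2}(x_j)$. Let $V$ and $V'$ be the unions of their cells for $T$ and $T'$, and let $\tau=10\vartheta\rho\le1$. By the Brunn--Minkowski inequality,
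\[
|V+B_\tau|\ge(1+\tau/\rho)|V|>|V'|.
\]
So there are $y\in V$ and $y'\in B_\tau(y)$ with $x_i=T'y'\notin\mathcal S$. This atom is within $5\rho^{1/4}$ of $\mathcal S$, and by \eqref{eq:sandwich},
\[
u_i\ge U(y')\ge U(y)-\vartheta\rho^C\ge\min_{\mathcal S}u-\vartheta\rho^C.
\]
Start from $\mathcal S=\{x_j\}$ and add $\lfloor\rho^{1/4}\rfloor$ atoms in this way. They all lie in $B_{\rho/2}(x_j)$. By (b), one atom $x_i$ of the final set has mass at least $\rho^{-d}$. Since $U\ge u_i$ on $V_i$, \eqref{eq:heavy} follows.

\medskip
\textit{Step 3.} [Local boundedness] Let $1\le r\le L$ and let $B=B_{4r}$ be a ball, with arbitrary center, containing no copy of $b$. We claim that for every $k\in\R$,
\begin{equation}\label{eq:dg}
\sup_{B_r}|U-k|\les\cK\cN,\qquad\cN=\Big(\fint_B|U-k|^{\frac12}\Big)^2+r^2L^{-d}+r^{-d}.
\end{equation}
Let $\bar\rho=\max_B\rho$ and fix a small $\alpha_0=\alpha_0(d,p)>0$. If $\bar\rho\ge r^{\alpha_0}$ or $r\les1$, then $\osc_BU\les r\bar\rho^p\les\cK r^{-d}$, and we are done. So assume that $\bar\rho\le r^{\alpha_0}$ and $r\gg1$.

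Let $\Lambda(s)=\sup_{B_s}(U-k)_+$. By \eqref{eq:sandwich} and \eqref{eq:heavy}, $\Lambda(2r)\les r^C\cN$. We will show that for $A\ge1$, $\sigma\ge r^{-1/2}$ and $r\le s<s+\sigma r\le2r$,
\begin{equation}\label{eq:absorb}
\Lambda(s)\le A^{-1}\Lambda(s+\sigma r)+C_A\sigma^{-C}\cK\cN,
\end{equation}
with exponents independent of $A$. Applying this successively with $\sigma=2^{-1},2^{-2},\dots$ down to $r^{-1/2}$, for a large constant $A$, gives \eqref{eq:dg}.

To prove \eqref{eq:absorb}, let $h=\Lambda(s)/2$. We may assume that $\Lambda(s+\sigma r)\le2Ah$ and $h\ge\vartheta r^2$. For $0\le l\le\frac14\log_2r$, set
\[
t_l=k+\frac{3-2^{-l}}2h,\qquad s_l=s+\frac{1+2^{-l}}2\sigma r,\qquad a_l=r^{-d}|\{U>t_l\}\cap B_{s_l}|.
\]
As $\alpha_0$ is small, $s_l-s_{l+1}$ is much larger than $\bar\rho$, and $t_{l+1}-t_l$ is much larger than the error $\vartheta\bar\rho^C$ in \eqref{eq:heavy}.

Let $t=(t_l+t_{l+1})/2$ and $v_i=(u_i-t)_+$. The atoms $x_j\in B_{s_l-2\bar\rho}$ with $v_j>0$ satisfy $v_j\le2Ah$, by \eqref{eq:sandwich}. Let $\mathcal W$ be the sum of $\rho(x_j)^C$ over these atoms. By \eqref{eq:heavy}, (b) and H\"older's inequality,
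\begin{equation}\label{eq:W}
\mathcal W\les\int_{\{U>t_l\}\cap B_{s_l}}\rho^C\les r^d\cK a_l^{1-\frac1{2d}}.
\end{equation}
Take a cut-off function $\chi$ equal to $1$ on $B_{s_{l+1}+\bar\rho}$, supported in $B_{s_l-5\bar\rho}$, with $|\nabla\chi|\les2^l/(\sigma r)$. Set $\chi_i=\chi(\hat x_i)$ and $\zeta_i=\chi_i^2v_i$. By \eqref{eq:cells},
\[
\sum_{i,j}|A_{ij}|(\zeta_j-\zeta_i)=\sum_i(|V_i'|-|V_i|)\zeta_i\les\vartheta Ah\mathcal W.
\]
If $|A_{ij}|>0$, then $u_j>u_i$, and Young's inequality gives
\[
\zeta_j-\zeta_i\ge\frac12\chi_j^2(v_j-v_i)-C\frac{(\chi_j-\chi_i)^2v_j^2}{u_j-u_i}.
\]
Indeed, this is trivial if $v_i=0$, and otherwise $u_j-u_i=v_j-v_i$. If $\chi_i\ne\chi_j$, Lemma \ref{lem:pair} gives $|A_{ij}|\les\rho^C(u_j-u_i)$. Hence, for $I=(t,t_{l+1})$,
\[
\int_{B_{s_{l+1}}}e_I\le\sum_{i,j}|A_{ij}|\chi_j^2(v_j-v_i)\les\Big(\frac{2^lAh}{\sigma r}\Big)^2\mathcal W.
\]
As long as $a_l$ is small, the relative isoperimetric inequality and the first inequality of \eqref{eq:bv} yield
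\[
2^{-l}h\,(r^da_{l+1})^{\frac{d-1}d}\les\int_{B_{s_{l+1}}}|\nabla\Theta_I(U)|\les\frac{2^lAh}{\sigma r}\mathcal W.
\]
With \eqref{eq:W} this gives
\[
a_{l+1}\le C_A16^l\sigma^{-2}\cK\,a_l^{\frac{2d-1}{2d-2}}.
\]
If $a_0\le c_A(\sigma/\cK)^C$, it follows that $a_l\le\exp(-r^c)$ for the last value of $l$. However, \eqref{eq:heavy} applied near a point where $\Lambda(s)$ is attained shows that $a_l\ges r^{-2d}$. Therefore $a_0\ge c_A(\sigma/\cK)^C$. Since $h^{1/2}a_0\les\cN^{1/2}$, \eqref{eq:absorb} follows.

\medskip
\textit{Step 4.} [Conclusion] In \eqref{eq:dg}, let $k$ be a median of $U$ in $B$. The relative isoperimetric inequality and \eqref{eq:bv}, with $I=(k,k+h)$ and $I=(k-h,k)$, give
\[
|\{|U-k|>h\}\cap B|\les r^d\big(\cK r^{2-d}/h\big)^{\frac d{2d-2}}.
\]
Since $\frac d{2d-2}>\frac12$, we get $\cN\les\cK r^{2-d}$, and thus $\osc_{B_r}U\les\cK r^{2-d}$.

Let $b^*=b+\frac L2(1,\dots,1)$. We join $y$ to $b^*$ by a chain of such balls, with boundedly many at each dyadic distance from $b$, and use $|\nabla U|\les\rho^p$ within bounded distance of $b$. This gives
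\begin{equation}\label{eq:osc}
|U(y)-U(b^*)|\les\sum_{s\ge|y-b|_L}K_s(b)s^{2-d}.
\end{equation}
Since $\int_{\T_L}U=0$, averaging \eqref{eq:osc} shows that $|U(b^*)|\les L^{-d}\sum_sK_s(b)s^2$. This proves \eqref{eq:green} for $U$.

Finally, $u(y)$ lies between two values of $U$ taken within distance $2\rho(y)^{1/4}$ of $y$. If $\rho(y)\le|y-b|_L$, this proves the bound for $u$. Otherwise $|u(y)-U(y)|\les\rho(y)^p\les K_s(b)s^{2-d}$ for some $s\sim1+|y-b|_L$, provided $q_0$ is large.
\end{proof}

Let $\cG_L$ be the solution of $-\Delta\cG_L=\delta_0-L^{-d}$ on $\T_L$ with zero mean.

\begin{proposition}\label{prop:quad}
Let $p=2$. There is $\alpha>0$ with the following property. If $r=|a-b|_L\ge1$, $|\kappa'-1|\le1/r$, and $\rho(y)\le(r+|y-b|_L)^\alpha$ for all $y$, then
\[
|u(a)-2\omega\cG_L(a-b)|\les r^{2-d-\alpha}.
\]
\end{proposition}
\begin{proof}
By \eqref{eq:osc}, the oscillation of $U$ at distance $\sim s\ge1$ from $b$ is $\les(r+s)^{C\alpha}s^{2-d}$. Taking for $I$ the range of $U$ in \eqref{eq:bv} and summing over scales, we get
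\begin{equation}\label{eq:grad}
\int_{\{|y-b|_L\le s\}}|\nabla U|\les s^{1+C\alpha}\qquad\text{for }s\ge r.
\end{equation}
Let $\beta=\frac1{d+1}$ and let $\chi$ be a standard mollifier at scale $\lambda=r^{1-\beta}$. For $y_0\in B_{r/2}(a)$, set $\zeta=\cG_L*\chi(\cdot-y_0)$. Then $|\nabla^k\zeta(y)|\les(\lambda+|y-y_0|_L)^{2-d-k}$ for $k=0,1,2$.

Since $p=2$, we have $\nabla U(y)=2(T'y-Ty)$. Taylor's formula and \eqref{eq:grad} give
\begin{align*}
U*\chi(y_0)=\int_{\T_L}\nabla\zeta\cdot\nabla U&=2\int_{\T_L}\big(\zeta(T'y)-\zeta(Ty)\big)dy+O(r^{1+C\alpha}\lambda^{-d})\\
&=\frac{2\omega}{\kappa'}\Big(\zeta(b)-\fint_{\T_L}\zeta\,d\mu\Big)+O(r^{2-d-\beta+C\alpha}).
\end{align*}
Here $\fint\zeta\,d\mu=\fint(\zeta(Ty)-\zeta(y))dy=O(L^{1-d+\alpha})$ and $\zeta(b)=\cG_L(y_0-b)+O(\lambda r^{1-d})$. By \eqref{eq:grad} again, $\fint_{B_{r/2}(a)}|U-U*\chi|\les\lambda r^{1-d+C\alpha}$. Altogether,
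\[
\fint_{B_{r/2}(a)}|U-2\omega\cG_L(\cdot-b)|\les r^{2-d-\beta+C\alpha}.
\]
Apply \eqref{eq:dg} on $B_{\delta r}(a)$, with $\delta=r^{-\beta^2}$ and $k=2\omega\cG_L(a-b)$. As $\delta^{-d}r^{-\beta}=\delta$, we find $|U-k|\les r^{2-d-\beta^2+C\alpha}$ on this ball. The same bound then holds for $|u(a)-k|$, and we choose $\alpha$ small.
\end{proof}

\section{The method of images}\label{sec:images}

For $q\ge q_0$ and $1\le z\le L$, define
\[
M(z)=\sup_\nu\ \sup_{w\ge z}\ \EE\fint_{\Sigma_w}\rho_\nu^q,
\]
where $\nu$ ranges over the reduced samples on $\T_L$. The function $M$ depends on $L$ and $q$. It is finite, non-increasing and at least $1$.

We use Proposition \ref{prop:green} in the following situation. The sample $\nu$ is reduced, $\xi$ is an orbit or a sum of at most $m$ single atoms, independent of $\nu$ and of mass $\bar\omega$, and
\[
\nu\le\mu\le\mu'=\mu+\omega\delta_b\le\nu+\xi.
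\]
With probability at least $1-e^{-cL}$, all the densities $\kappa$ involved lie in $[\frac12,2]$. Since $|u|+|U|\les L^p$ always, the complementary event is negligible in all that follows, and we ignore it. By Lemma \ref{lem:stab} we may then take $\rho=\rho_\nu+C(1+\bar\omega)^4$, which does not depend on the positions of the atoms of $\xi$.

If $b$ is uniform in $\Sigma_z$, a uniform point of $B_s(b)$ has density $\les1/|\Sigma_{z+s}|$ on $\Sigma_{z+s}$. Hence, for all $s$,
\begin{equation}\label{eq:K}
\EE\big[\bar\omega K_s(b)\,\big|\,b\in\Sigma_z\big]+\EE\big[K_s(b)\,\big|\,b\in\Sigma_z\big]\les M(z).
\end{equation}

\begin{proposition}\label{prop:images}
Every full sample $\mu$ satisfies
\[
\Big|\frac{\EE F(\mu)}{L^d}-f_\T(L^d)\Big|\les\begin{cases}M(L)L^{2-d}&\text{for translations,}\\[2pt] L^{-1}\sum_{z\le L}M(z)z^{3-d}&\text{for reflections.}\end{cases}
\]
\end{proposition}
\begin{proof}
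We replace the orbits one at a time by $m$ single atoms. Let $\nu$ be the sample formed by the other blocks, and let $\xi=\sum_{i\le m}\omega_i\delta_{x_i}$ be either the orbit or its replacement. For $j<i$, let $u_{ij}^t$ be the function $u$ of Proposition \ref{prop:green} for the addition of $\omega_j\delta_{x_j}$ to $\nu+t\delta_{x_i}+\sum_{l<j}\omega_l\delta_{x_l}$. By \eqref{eq:deriv},
\begin{equation}\label{eq:lind}
F(\nu+\xi)-F(\nu)=\sum_i\int_0^{\omega_i}\phi_{\nu+t\delta_{x_i}}(x_i)\,dt+\sum_{j<i}\int_0^{\omega_i}u^t_{ij}(x_i)\,dt.
\end{equation}
Each pair $(\omega_i,x_i)$ has the same law for both choices of $\xi$. So the first sum has the same expectation in both cases.

We bound the second sum by \eqref{eq:green} and \eqref{eq:K}, with $b=x_j$. For single atoms, integrating first in $x_i$ gives
\[
M(L)L^{-d}\sum_ss^2\log(2+L/s)\les M(L)L^{2-d}.
\]
For a translation orbit, $|x_i-x_j|_L\ge L/2$ gives the same bound. For a reflection orbit, $|x_i-x_j|_L\ge2\dist(x_j,\Sigma)$. The event $x_j\in\Sigma_z\setminus\Sigma_{z/2}$, or $x_j\in\Sigma_1$ if $z=1$, therefore contributes at most
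\[
C\frac zLM(z)\sum_s\frac{s^2}{(s+z)^d}\les\frac1LM(z)z^{3-d}.
\]
There are at most $L^d$ replacements, and we conclude by \eqref{eq:quot}.
\end{proof}

\section{Moment bounds}\label{sec:moments}

Fix $0<\eps<\frac1{100}$. Let $\nu$ be a reduced sample, and complete it to a full sample $\mu$ with independent single atoms. Let $\cB(x,R)$ be the event that $\mu$ has an edge of length more than $R^{4\eps}$ with an endpoint in $B_R(x)$.

\begin{lemma}\label{lem:tail}
For every $x$ and every dyadic $R\gg_\eps1$,
\[
\PP[\rho_\nu(x)>R^{40\eps}]\les_\eps\sum_{R\le R'\le L/100}\PP[\cB(x,R')]+\exp(-R^{c_\eps}).
\]
\end{lemma}
\begin{proof}
As $\rho_\nu\les L^8$, we may assume that $R^{40\eps}\les L^8$. By Lemma \ref{lem:disc}, $F(\mu)\les L^{d+\eps p}$ outside an event of probability $\exp(-L^{c_\eps})$. Lemma \ref{lem:morrey} with $S=T$ then shows that $\PP[\cB(x,R')]\les_\eps\exp(-R'^{c_\eps})$ for $R'>L/100$. Here we use that $B_{\sqrt dL}$ covers the torus and that $\cB(x,R')$ is empty if $R'^{4\eps}\ge\sqrt dL$.

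Suppose that no $\cB(x,R')$ with $R'\ge R$ occurs, that $\mu-\nu$ has mass at most $R^{4\eps}$, and that both densities lie in $[\frac12,2]$. The edges $(x',y)$ of $\mu$ then have length $\les(R+|y-x|_L)^{4\eps}$. By Lemma \ref{lem:stab}, so do those of $\nu$. Thus the function $R^{40\eps}+|y-x|_L/10$ satisfies (a) with exponent $\frac18$.

It also satisfies the strengthened form of (b), provided that for every dyadic $r\ge R^{40\eps}/2$ the ball $B_{22r}(x)$ contains at most $r^{d+1/2}$ atoms and, if $r\le L$, at most $r^{1/8}$ atoms of mass less than $r^{-d}$. These numbers have means $\les r^d$ and $\les1$, so the Chernoff bound concludes the proof.
\end{proof}

Define the non-decreasing function
\[
H(L)=1+\sup\big\{L'^{\,1-d}\,|\EE F(\mu)-f_\infty L'^d|\ :\ L'\le L,\ \mu\text{ a full sample on }\T_{L'}\big\}.
\]
Lemma \ref{lem:tail} with $R\ge L$ shows that $M(1)\les_{q,\eps}L^\eps$ for every $\eps>0$. By \eqref{eq:quot} and Proposition \ref{prop:images},
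\[
|f_\T(n)-f_\T(mn)|+|f_Q(n)-f_\T(mn)|\les_\eps n^{\frac{\eps-1}d}.
\]
Since $f_Q(n)\to f_\infty$, we get $f_\T(n)\to f_\infty$. Summing along the sequence $m^kn$ gives a first rate:
\begin{equation}\label{eq:first}
H(L)\les_\eps L^\eps\qquad\text{for every }\eps>0.
\end{equation}
The next proposition turns a rate into a better moment bound.

\begin{proposition}\label{prop:moments}
For every $q\ge q_0$ and $1\le z\le L$,
\[
M(z)\les_q1+H(2L)^{\frac12}z^{-\frac14}.
\]
\end{proposition}
\begin{proof}
Let $\eps=1/(160q)$ and $1\ll_\eps R\le L/100$. Choose $\ell\in[R,2R]$ dividing $L/2$, and a multiple $w\sim z+R$ of $\ell$ with $w\ge z+10R$. If $w>L/8$, replace it by $L$.

We partition $\T_L$ into cubes $P_i$. The slab $\Sigma_w$ is tiled by \emph{small} cubes of side $\ell$. Its complement, if not empty, consists of $m$ \emph{large} cubes of side at least $L/4$. Each $P_i$ lies in a fundamental domain of $\Gamma$.

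Let $\kappa_i=\mu(P_i)/|P_i|$, and on each $P_i$ let $S$ be the optimal map from $\kappa_i\one_{P_i}$ to $\mu|_{P_i}$. With $\Psi_i=\fint_{P_i}\psi$, we have
\begin{equation}\label{eq:gap}
G:=\sum_i\kappa_i\int_{P_i}g(Sy,y)\,dy=\sum_iF_{P_i}(\mu)-F(\mu)-\sum_i\mu(P_i)\Psi_i.
\end{equation}

\medskip
\textit{Step 1.} [The costs] The number $N_i$ of atoms in $P_i$ is a sum of independent Bernoulli variables, with $\EE N_i=|P_i|$. Given $N_i$, these atoms are independent and uniform in $P_i$, with i.i.d.\ weights. Thus
\[
\EE F_{P_i}(\mu)=|P_i|^{\frac pd}\,\EE\big[N_i^{1-\frac pd}f_Q(N_i)\one_{\{N_i\ge1\}}\big].
\]
By concentration of $N_i$ and Taylor's formula, $\EE[(N_i/|P_i|)^{1-p/d}\one_{\{N_i\ge1\}}]=1+O(1/|P_i|)$. By \eqref{eq:quot}, $f_Q(N)\le f_\infty+H(2N^{1/d})N^{-1/d}$. We use \eqref{eq:first} for the small cubes and $N_i\le L^d$ for the large ones. Since $\EE F(\mu)\ge f_\infty L^d-H(L)L^{d-1}$, we obtain
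\[
\sum_i\EE F_{P_i}(\mu)-\EE F(\mu)\le C|\Sigma_w|R^{-\frac12}+CH(2L)L^{d-1}.
\]

\medskip
\textit{Step 2.} [The imbalance of mass] Since $\sum_i|P_i|\Psi_i=0$, the last sum in \eqref{eq:gap} has expectation $\sum_i\Cov(\mu(P_i),\Psi_i)$. By independence of the blocks $\xi$ of $\mu$,
\[
\Cov(\mu(P_i),\Psi_i)=\sum_\xi\EE\big[(\xi(P_i)-\EE\xi(P_i))(\Psi_i(\mu)-\Psi_i(\mu-\xi))\big].
\]
We add the atoms $b$ of $\xi$ one by one to the reduced sample $\mu-\xi$, and call $U_b$ the corresponding functions $U$. Then $|\Psi_i(\mu)-\Psi_i(\mu-\xi)|\le\sum_b\fint_{P_i}|U_b|$. For a cube $P$ of side $\ell'$, \eqref{eq:green} gives
\[
\fint_P|U_b|\les\sum_sK_s(b)\frac{s^2\log(2+\ell'/s)}{(s+\ell')^d},\qquad\sum_s\frac{s^2\log(2+\ell'/s)}{(s+\ell')^d}\les\ell'^{\,2-d}.
\]
Recall that $\Sigma_w$ is $\Gamma$-invariant. By \eqref{eq:K}, the terms with $\xi(P_i)$ add up to at most $C|\Sigma_w|M(z)R^{2-d}$ for the small cubes, and to at most $CM(L)L^2$ for the large ones. As $\EE\xi(P_i)\le m|P_i|L^{-d}$, the remaining terms add up to at most $C\sum_\xi\sum_b\EE\fint_{\T_L}|U_b|\les M(L)L^2$.

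Using Step 1, $d\ge3$ and $w\ges\max(R,\sqrt{zR})$, we find
\[
\frac{\EE G}{|\Sigma_w|}\les AR^{-\frac12},\qquad\text{where }A=H(2L)z^{-\frac12}+M(z).
\]

\medskip
\textit{Step 3.} [Conclusion] For $x\in\Sigma_z$, the ball $B_{8R}(x)$ is covered by small cubes. By Lemma \ref{lem:disc}, outside an event of probability $\exp(-R^{c_\eps})$ these satisfy $\kappa_i\ge\frac12$ and $\int_{P_i}|Sy-y|^p\les R^{d+\eps p}$. By Lemma \ref{lem:morrey}, outside another such event, $\cB(x,R)$ can occur only if $B_{8R}(x)$ contributes at least $R^d$ to $G$. Markov's inequality and Fubini's theorem give
\[
\fint_{\Sigma_z}\PP[\cB(x,R)]\,dx\les_\eps\frac{\EE G}{|\Sigma_w|}+\exp(-R^{c_\eps})\les_\eps AR^{-\frac12}.
\]
By Lemma \ref{lem:tail},
\[
\EE\fint_{\Sigma_z}\rho_\nu^q\les_q\sum_RR^{40\eps q}\min(1,AR^{-\frac12})\les A^{\frac12}.
\]
Since $A$ is non-increasing in $z$, this shows that $M(z)\les_q(H(2L)z^{-1/2}+M(z))^{1/2}$. As $M(z)$ is finite, the claim follows.
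\end{proof}

\section{Proof of the main results}\label{sec:proofs}

\subsection{Upper bounds}
By \eqref{eq:first} and Proposition \ref{prop:moments},
\begin{equation}\label{eq:bulk}
M(L)\les_q1\qquad\text{for every }q\ge q_0.
\end{equation}
Proposition \ref{prop:images} now gives $|f_\T(n)-f_\T(mn)|\les n^{(2-d)/d}$. Summing along $m^kn$ proves \eqref{eq:torus}.

Let $\mathfrak l(L)=\log(2+L)$ if $d=3$, and $\mathfrak l(L)=1$ if $d\ge4$. By \eqref{eq:torus} and Propositions \ref{prop:images} and \ref{prop:moments},
\[
H(L)\les\sum_{z\le L}\big(1+H(2L)^{\frac12}z^{-\frac14}\big)z^{3-d}\les\mathfrak l(L)+H(2L)^{\frac12}.
\]
Hence $J=1+H/\mathfrak l$ satisfies $J(L)\le CJ(2L)^{1/2}$, so that $J(L)\le C^2J(2^kL)^{2^{-k}}$ for all $k$. Letting $k\to\infty$ and using \eqref{eq:first}, we obtain
\begin{equation}\label{eq:H}
H(L)\les\mathfrak l(L).
\end{equation}
By \eqref{eq:quot}, this contains the upper bound in \eqref{eq:cube}.

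\subsection{The lower bound on the cube}
Let $L=n^{1/d}$, $Q_L=(0,L)^d$, and let $\mu$ be the full sample made of single atoms. By \eqref{eq:torus}, it is enough to prove that
\begin{equation}\label{eq:lower}
\EE[F_{Q_L}(\mu)-F(\mu)]\ges L^{d-1}\mathfrak l(L).
\end{equation}
The sample is stationary, so by \eqref{eq:bulk} all moments of $\rho(x)=\rho_\mu(x)$ are bounded uniformly in $x$ and $L$. The same is true of $\kappa$. By duality on the cube, for any numbers $\zeta_i$,
\begin{equation}\label{eq:dual}
F_{Q_L}(\mu)-F(\mu)\ge\sum_{x_i\in Q_L}\omega_i\zeta_i+\kappa\int_{Q_L}\min_{x_i\in Q_L}\big(g(x_i,y)-\zeta_i\big)dy.
\end{equation}
We also have
\[
\phi(x)+\psi(y)\le\psi(y)-\psi(x)\les|x-y|(\rho(y)+|x-y|)^{\frac{p-1}4}.
\]
Therefore
\begin{equation}\label{eq:local}
g(x,y)\le|x-y|+\rho(y)^{\frac14}\quad\Longrightarrow\quad|x-y|\les\rho(y)^{\frac14}.
\end{equation}

\medskip
\textit{Step 1.} [The case $d\ge4$] Take $\zeta_i=0$ and let $g_2(y)=\min_{x_i\ne Ty}g(x_i,y)$. The integrand in \eqref{eq:dual} is nonnegative, and it is at least $g_2(y)$ when $Ty\notin Q_L$. By stationarity,
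\[
\EE[F_{Q_L}(\mu)-F(\mu)]\ges L^{d-1}\EE\big[\kappa\,g_2(0)\,|T(0)|\big].
\]
We have $\PP[|T(0)|\le\delta]\les\delta^d$. For a large constant $A$, with probability at least $\frac9{10}$ we have $\rho(0)\le A$ and the atoms in $B_{2A}$ are $A^{-3}$-separated. On this event, \eqref{eq:local} and Lemma \ref{lem:pair} give $|\{g_2\le\delta\}\cap B_1|\le C_A\delta$ for $\delta\le1$. By stationarity, $\PP[g_2(0)\le\delta]\le\frac1{10}+C_A\delta$. Choosing $\delta$ small proves \eqref{eq:lower}.

\medskip
\textit{Step 2.} [The flux through a plane] Let $d=3$. In this step and the next, subscripts $1,2,3$ on points denote coordinates. For a bounded function $\eta$ which is periodic in the last two coordinates, set
\[
\Phi_s(\eta)=\kappa\int_{\R\times(0,L)^2}\eta(Ty)\big(\one_{\{(Ty)_1>s\}}-\one_{\{y_1>s\}}\big)dy.
\]
Fix a smooth $\theta\ge0$ supported in $(-1,1)$ with $\theta(0)=1$. For $r\le L/8$, let $\eta_r(x)=\prod_k\theta(x_k/r)$, periodized in the last two coordinates. We claim that
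\begin{equation}\label{eq:flux}
\EE|\Phi_0(\eta_r)|\ges r^{\frac32}\qquad\text{for }1\ll r\le L/8.
\end{equation}
The variable $\Xi=\int\eta_r\,d\mu-\kappa\int\eta_r$ is a sum of independent centered terms, with $\EE\Xi^2\sim r^3$ and $\EE\Xi^4\les r^6$. Hence $\EE|\Xi|\ges r^{3/2}$.

On the other hand, $|\nabla^2\eta_r|\les r^{-2}$ on a set of volume $\les r^3$. So, up to errors of order $r$ in $L^1(\PP)$,
\[
\Xi=\kappa\int\big(\eta_r(Ty)-\eta_r(y)\big)dy\approx\sum_k\kappa\int\partial_k\eta_r(Ty)\,(Ty-y)_k\,dy,
\]
and the term $k=1$ equals
\[
\int_\R\Phi_s(\partial_1\eta_r)\,ds\approx\int_\R\frac1r\theta'\Big(\frac sr\Big)\Phi_s\big(\eta_r(\cdot-se_1)\big)ds.
\]
By stationarity and the symmetry between the coordinates, $\EE|\Xi|\les\EE|\Phi_0(\eta_r)|+r$. This proves \eqref{eq:flux}.

\medskip
\textit{Step 3.} [The case $d=3$] For a small $\delta>0$, let
\[
\zeta=\delta\sum_r\sum_a\pm r^{\frac12}\eta_r(\cdot-a).
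\]
Here $r$ runs over the numbers $2^{-j}L$ allowed in \eqref{eq:flux}, $a$ runs over $\{0\}\times(2r\Z/L\Z)^2$, and the sign is that of $\Phi_0(\eta_r(\cdot-a))$. Then
\[
|\nabla\zeta(x)|\les\delta(1+|x_1|)^{-\frac12},\qquad\EE\Phi_0(\zeta)\ges\delta\sum_r(L/r)^2r^2\sim\delta L^2\log L.
\]
We use \eqref{eq:dual} with $\zeta_i=\zeta(\hat x_i)$. If $y\in V_j$, that is $Ty=x_j$, then
\[
\min_i\big(g(x_i,y)-\zeta_i\big)\ge-\zeta_j-\sum_i\big(\zeta_i-\zeta_j-g(x_i,y)\big)_+.
\]
By \eqref{eq:local}, only atoms within $C\rho^{1/4}$ of $y$ contribute to the sum. On $V_j$, the function $g(x_i,\cdot)\ge0$ differs from $c_{ij}$ by a constant. By Lemma \ref{lem:pair}, the integral over $V_j$ of the term of index $i$ is $\les\rho^C(\zeta_i-\zeta_j)^2$. The sums therefore contribute at most $C\delta^2\kappa\int_{Q_L}\rho^C(1+y_1)^{-1}dy$, whose expectation is $\les\delta^2L^2\log L$.

The other terms in \eqref{eq:dual} add up to $\Phi_0(x\mapsto\zeta(\hat x))$, because $\zeta$ is supported in $\{|x_1|\le L/8\}$ and $|(Ty-y)_1|\le L/2$. This differs from $\Phi_0(\zeta)$ by at most a constant times the mass crossing $\{x_1=0\}$, which has expectation $\les L^2$. Thus
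\[
\EE[F_{Q_L}(\mu)-F(\mu)]\ge(c\delta-C\delta^2)L^2\log L-CL^2.
\]
Choosing $\delta$ small proves \eqref{eq:lower}, and hence \eqref{eq:cube}.

\subsection{The quadratic case}
Let $p=2$. We go back to \eqref{eq:lind} and replace $u_{ij}^t(x_i)$ by $2\omega_j\cG_L(x_i-x_j)$ whenever the error can be controlled by Proposition \ref{prop:quad}. We may assume that $\alpha\le\frac12$, and we take $q$ large.

Consider a reflection orbit with $b=x_j\in\Sigma_z\setminus\Sigma_{z/2}$ and $z\ge2$. If the hypothesis on $\rho$ in Proposition \ref{prop:quad} fails, then $\fint_{B_s(b)}\rho^q\ges s^{\alpha q-3}$ for some dyadic $s\ge z$ in dimension three, and likewise with $d$ in place of $3$ in general. By the argument for \eqref{eq:K}, this has conditional probability $\les M(z)/z$. The hypothesis on $\kappa'$ fails with probability $\les L^{2-d}\les1/z$. On these events we use \eqref{eq:green} and the Cauchy--Schwarz inequality. The conditional expectation of the error is therefore $\les M(z)z^{2-d-\alpha}$.

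The same argument gives an error $\les L^{2-d-\alpha}$ for translation orbits, by \eqref{eq:bulk}. For single atoms at distance $\sim z$ it gives $z^{2-d-\alpha}$, and hence again $L^{2-d-\alpha}$ on average. In this last case the main term vanishes, since $\cG_L$ has zero mean.

We now sum over the $n=L^d/m$ replacements. For translations we obtain
\[
f_\T(n)-f_\T(mn)=\EE[\omega^2]\sum_{\gamma\in\frac L2\{0,1\}^d\setminus\{0\}}\cG_L(\gamma)+O(L^{2-d-\alpha}).
\]
Let $\cG_\infty$ be the fundamental solution of $-\Delta$ on $\R^d$, and let $k_t$ be the heat kernel of $\T$. Then
\[
\mathcal R:=\lim_{x\to0}(\cG_1-\cG_\infty)(x)=\int_0^\infty\big(k_t(0)-1-(4\pi t)^{-\frac d2}\big)dt=\frac{Z_d(1)}{4\pi^2},
\]
where the last equality is the Mellin representation of $Z_d$. Summing over all $m$ translations gives $\sum_\gamma\cG_L(\cdot+\gamma)=\cG_{L/2}$. Hence the sum over $\gamma\neq0$ above equals $\mathcal R\,((L/2)^{2-d}-L^{2-d})$, that is $\mathcal R\,(n^{(2-d)/d}-(mn)^{(2-d)/d})$. Telescoping along $m^kn$ yields
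\[
f_\T(n)=f_\infty+\EE[\omega^2]\,\mathcal R\,n^{\frac{2-d}d}+O\big(n^{\frac{2-d-\alpha}d}\big).
\]
Since $\EE[\omega^2]$ is $2$ for $\fbi$ and $1$ for $\fref$, Theorem \ref{thm:torus} is proved.

For reflections and $d=3$, Proposition \ref{prop:moments} and \eqref{eq:H} give $M(1)\les\sqrt{\log L}$. Bounding the contribution of $\Sigma_1$ as in Proposition \ref{prop:images}, we get
\[
f_Q(n)-f_\T(mn)=\EE[\omega^2]\sum_{\gamma\ne\mathrm{id}}\EE\big[\cG_L(\gamma X-X)\one_{\{X\notin\Sigma_1\}}\big]+O\Big(\frac{\sqrt{\log L}}L\Big).
\]
Here $\cG_L(x)=(4\pi|x|_L)^{-1}+O(1/L)$. For each of the three reflections of a single coordinate, $|\gamma X-X|_L$ is uniform in $[0,L/2]$, so the expectation is $\frac{\log L}{2\pi L}+O(1/L)$. The other elements of $\Gamma$ contribute $O(1/L)$. Since $L=2n^{1/3}$, the main term is $\frac{\EE[\omega^2]}{4\pi}n^{-1/3}\log n$. Together with \eqref{eq:torus}, this completes the proof of Theorem \ref{thm:cube}.

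\subsection{Strong convergence}
We finally prove Corollary \ref{cor:strong}. Apply Theorem \ref{thm:xu} to the cost $\dist^p+t\dist^q$, and take the left derivative at $t=0$. On each side this selects the largest $q$-cost among the $p$-optimal solutions. Hence the average $q$-cost of the optimal matching is at most that of the optimal map $T$ with exponential weights. For the cube, $T$ is the restriction of the optimal map of the reflected sample. In both cases, \eqref{eq:bulk} and rescaling give the bound $C_qn^{-q/d}$.

Let $\mathcal C_n=n^{p/d-1}\sum_i\dist(X_i,Y_{\pi(i)})^p$, seen as a function on $[0,1]^{2nd}$. Then
\[
|\nabla\mathcal C_n|^2\les n^{\frac{2p}d-2}\sum_i\dist(X_i,Y_{\pi(i)})^{2p-2}.
\]
The uniform measure on $[0,1]^{2nd}$ is a $1$-Lipschitz image of the standard Gaussian measure, so it satisfies the dimension-free $L^q$ Poincar\'e inequality of \cite{Pis}. By Jensen's inequality and the first part, for large $q$,
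\[
\EE|\mathcal C_n-\EE\mathcal C_n|^q\les_q\EE|\nabla\mathcal C_n|^q\les_qn^{q(\frac1d-\frac12)}.
\]
Since $d\ge3$, this is summable for large $q$, and the Borel--Cantelli lemma concludes the proof.

\end{document}
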